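\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{mainthm}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb C}\newcommand{\bbZ}{\mathbb Z}\newcommand{\bbR}{\mathbb R}
\newcommand{\bbF}{\mathbb F}\newcommand{\bbN}{\mathbb N}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}\newcommand{\cZ}{\mathcal Z}
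\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\rank}{rank}

\title{Hyperfinite subfactors are wild at indices $5$ and $3+\sqrt5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the hyperfinite subfactors with standard invariant $A_3*A_4$, at index $3+\sqrt5$, are not classifiable by countable structures, as conjectured by Afzaly, Morrison and Penneys. We attach such a subfactor to each ergodic transformation, so that two of these subfactors are isomorphic exactly when the transformations are conjugate. The same holds for every free product of two nontrivial irreducible finite depth standard invariants other than $A_3*A_3$, and for the Temperley-Lieb invariant $A_\infty$ at index $3+\sqrt5$ and at every integer index from $5$ on. The subfactors are built from biunitary connections which behave like expanders.
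\end{abstract}

\maketitle

\section*{Introduction}

A finite index subfactor $N\subset M$ is hyperfinite if $N$ and $M$ are copies of the hyperfinite II$_1$ factor. To classify hyperfinite subfactors of small index one has to do two things: list the possible standard invariants, and then describe the subfactors which have a given one. This article is about the second task.

Popa proved that an amenable standard invariant, for instance one of finite depth, belongs to exactly one hyperfinite subfactor \cite{Pop94}. The list of standard invariants is now known up to index $5\frac14$ \cite{JMS14,IMPPS15,AMP23}. In the interval $(4,5\frac14]$, the only irreducible ones of infinite depth are the Temperley-Lieb invariants $A_\infty$, and the Fuss-Catalan invariant $A_3*A_4$ of \cite{BJ97} together with its dual, at index $3+\sqrt5$. For 1-supertransitive subfactors, Liu, Morrison and Penneys continued the list to index $6\frac15$, except for the composite subfactors at index $6$ \cite{LMP15}.

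As they point out, index $6$ is also where the second task is known to break down. Bisch, Nicoara and Popa found a continuum of hyperfinite subfactors of index $6$ with one standard invariant \cite{BNP07}. Brothier and Vaes then showed that $A_3*D_4$ has the following property \cite{BV15}. Call a standard invariant \emph{wild} if there is a Borel assignment
\[
\Delta\longmapsto (N_\Delta\subset M_\Delta)
\]
from ergodic measure preserving automorphisms of $[0,1]$ to hyperfinite subfactors with this standard invariant, such that two of the subfactors are isomorphic if and only if the automorphisms are conjugate. For a wild invariant, the isomorphism relation of the hyperfinite subfactors is not classifiable by countable structures \cite{Hjo01}, and it is not Borel \cite{FRW11}.

These examples come from Bernoulli shifts of groups, so their indices are composite integers. Afzaly, Morrison and Penneys conjectured that the same phenomenon already occurs for $A_3*A_4$, and proposed $A_3*A_5$ as a test case \cite[Question 8]{AMP23}. For $A_\infty$, Brothier and Vaes list as open both the existence and the uniqueness of a hyperfinite subfactor at a given index above $4$ \cite[Section 1]{BV15}. Existence is now known at various indices, including $5$ and $3+\sqrt5$ by Bisch and C\'aceres \cite{BC25}, and all larger integers by Kitamura \cite{Kit26}. We know of no earlier result on uniqueness for these subfactors. Nor do we know of an earlier pair of non-isomorphic hyperfinite subfactors below index $6$ with the same standard invariant.

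We prove the following.

\begin{mainthm}\label{thm:Main}
The following standard invariants are wild.
\begin{enumerate}[(1)]
\item The free product $\cP^1_\bullet*\cP^2_\bullet$ of any two irreducible finite depth subfactor planar algebras whose indices are greater than $1$ and not both equal to $2$. This includes $A_3*A_4$ and $A_3*A_5$.
\item The Temperley-Lieb invariant $A_\infty$ at index $3+\sqrt5$, and at every integer index $n\geq5$.
\end{enumerate}
\end{mainthm}

The exception in (1) is necessary, since $A_3*A_3$ is amenable. Together with the results quoted above, part (1) decides exactly when the standard invariant is a complete invariant at small index, away from $A_\infty$.

\begin{cor*}
An irreducible standard invariant with index in $(4,5\frac14]$ and principal graph other than $A_\infty$ either has finite depth and belongs to exactly one hyperfinite subfactor, or is wild.
\end{cor*}

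There is no group behind $A_3*A_4$, so we need a substitute for Bernoulli shifts. We use infinite stacks of biunitary connections with an expansion property. Expansion forces a spectral gap, which makes a certain type III equivalence relation an invariant of the subfactor. The flow of this equivalence relation remembers $\Delta$. The main difficulty is to find expanding connections. We twist a product of two flat connections by a unitary close to $1$, chosen on two different scales. Any approximate symmetry of the twisted connection is then approximately invariant under an ordinary group, and we arrange for that group to have property (T).

Several ingredients have a history. Spectral gap was used to tell actions on the hyperfinite factor apart by Jones \cite{Jon83}, and it was made into a general rigidity method by Popa \cite{Pop08}. Quantum expanders are commonly obtained from property (T); see \cite{Pis15}, and \cite{BCV25} for quantum groups. Non-stationary sequences of connections are studied in \cite{DGGJ22}, and intersections of standard invariants of commuting squares in \cite{Nic26}. Our twists are analogous to the twisted tensor products of Hadamard matrices in \cite{Bur15}. Generation results for quantum permutation groups were used to construct hyperfinite $A_\infty$ subfactors in \cite{Kit26}.

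We do not treat $A_\infty$ below index $5$. We also leave open whether every non-amenable standard invariant which has one hyperfinite realization has many.

\subsection*{Outline}
Section \ref{sec:Connections} introduces expanding sequences of connections. In Section \ref{sec:main} we show that a planar algebra cut out by such sequences is wild, which reduces Theorem \ref{thm:Main} to their construction. We construct them for free products in Section \ref{sec:Free}, and for $A_\infty$ in Section \ref{sec:TL}. A Lie algebra computation needed in Section \ref{sec:Free} is carried out in Appendix \ref{sec:Appendix}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Connections and expanders}\label{sec:Connections}

\subsection{Notation for connections}

This subsection recalls Ocneanu's connections and Jones' graph planar algebra. See \cite{EK98,AH99,Jon00,MP14} for details.

A \emph{weighted set} is a finite set $V$ with a function $\mu:V\to(0,\infty)$. For weighted sets $V$ and $W$, a \emph{$V$--$W$ space} is a finite dimensional Hilbert space $H=\bigoplus_{v,w}H_{vw}$. Linear maps between such spaces, including the elements of $\End(H)$, always preserve the grading. Products and conjugates are given by
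\[
(HK)_{vz}=\bigoplus_w H_{vw}\otimes K_{wz},\qquad \bar H_{wv}=\overline{H_{vw}},
\]
and $\one$ is the unit for this product. The cup $\one\to H\bar H$ sends $1_v$ to $\sum_w\sqrt{\mu(w)/\mu(v)}\sum_\xi\xi\otimes\bar\xi$, where $\xi$ runs over an orthonormal basis of $H_{vw}$. Caps are the adjoints of cups. We put
\[
\Tr(x)=\sum_{v,w}\mu(v)\mu(w)\operatorname{trace}(x_{vw}),\qquad \|x\|_2^2=\Tr(x^*x).
\]
Rotating strands with cups and caps preserves $\|\cdot\|_2$. Closing off a strand on either side is a partial trace, and it preserves $\Tr$. The norm $\|\cdot\|_2$ is equivalent to the Hilbert-Schmidt norm, with constants depending only on the weights.

Fix a finite connected bipartite graph with vertices $V_+\sqcup V_-$, weighted by its Frobenius-Perron vector. Its edges span a $V_+$--$V_-$ space $X$. Let $X^{[j]}=X\bar XX\cdots$ have $j$ factors. The graph planar algebra $\cG_\bullet$ has $\cG_{j,+}=\End(X^{[j]})$.

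\begin{defn}
A \emph{connection} $\rho=(H_+,H_-,U_\rho)$ on $X$ consists of $V_\pm$--$V_\pm$ spaces $H_\pm$ and a unitary $U_\rho:H_+X\to XH_-$ whose one-click rotation is also unitary. A \emph{map} $S:\rho\to\sigma$ is any pair $(S_+,S_-)$ of linear maps between the underlying spaces. We put $\|S\|_2^2=\|S_+\|_2^2+\|S_-\|_2^2$. The \emph{defect} of $S$ is
\[
\partial S=U_\sigma(S_+\otimes1_X)-(1_X\otimes S_-)U_\rho .
\]
A \emph{morphism} is a map with defect zero, and $\Mor(\rho)$ is the algebra of morphisms $\rho\to\rho$.
\end{defn}

Connections and their morphisms form a rigid C$^*$-tensor category with simple unit $\one$, in which $U_{\rho\sigma}=(U_\rho\otimes1)(1\otimes U_\sigma)$ and the cups and caps are morphisms. In particular a closed $\rho$-loop is a scalar $d(\rho)$. The numbers $d(\rho)$, $\Tr(1_{H_\pm})$ and $\dim H_\pm$ agree up to factors bounded in terms of $X$.

Using $U_\rho$ and its rotations we get unitaries $U_\rho^{[j]}:H_+X^{[j]}\to X^{[j]}H_\pm$. An element $y\in\cG_{j,+}$ is \emph{flat} for $\rho$ if $U^{[j]}_\rho(1\otimes y)=(y\otimes1)U^{[j]}_\rho$. The flat elements form a planar $*$-subalgebra. Encircling by a normalized $\rho$-loop defines
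\[
\Phi_\rho(y)=d(\rho)^{-1}(\mathrm{id}\otimes\Tr_{H_\pm})\big(U^{[j]}_\rho(1\otimes y)U_\rho^{[j]*}\big).
\]
This is a contraction for $\|\cdot\|_2$ whose fixed points are the flat elements. We have $\Phi_{\rho\sigma}=\Phi_\rho\Phi_\sigma$, and $\Phi_{\rho\oplus\sigma}$ is the average of $\Phi_\rho$ and $\Phi_\sigma$ weighted by $d(\rho)$ and $d(\sigma)$. An automorphism of the bipartite graph gives an invertible connection, and its $\Phi$ is the induced automorphism of $\cG_\bullet$.

\subsection{Expanding sequences}

\begin{defn}
For connections $\gamma,\beta$, let $\gap(\gamma,\beta)$ be the infimum of $\|\partial S\|_2$ over all maps $S:\gamma\to\beta$ with $\|S\|_2=1$. Write $\rho\bar\rho=\one\oplus\rho^\circ$, where $\one$ is the range of the cup.

Let $c>0$. A sequence of connections $(\rho_k)$ is \emph{$c$-expanding} if $d(\rho_k)\to\infty$ and, for each $r$, all large enough $k$ satisfy
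\[
\gap(\gamma,\rho_k^\circ)\geq c\quad\text{for every connection $\gamma$ with $d(\gamma)\leq r$.}
\]
\end{defn}

The point of the definition is that $c$ does not depend on $r$.

\begin{lem}\label{lem:Defect}
Let $S:\gamma\to\beta$ be a map.
\begin{enumerate}[(1)]
\item Adjoints and rotations of $S$ have the same $\|S\|_2$ and the same $\|\partial S\|_2$. Hence $\gap(\gamma,\pi\beta\sigma)=\gap(\bar\pi\gamma\bar\sigma,\beta)$ and $\gap(\gamma,\bar\beta)=\gap(\bar\gamma,\beta)$.
\item If $\beta=\bigoplus\beta_i$ and $S$ has components $S_i$, then $\|\partial S\|_2^2=\sum\|\partial S_i\|_2^2$.
\item The positive map $D=(SS^*)^{1/2}:\beta\to\beta$ has the same rank and norm $\|\cdot\|_2$ as $S$, and $\|\partial D\|_2\leq\sqrt2\,\|\partial S\|_2$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $\partial(S^*)=-U_\gamma(\partial S)^*U_\beta$. Suppose that $S':\bar\pi\gamma\to\beta$ is the rotation of a map $S:\gamma\to\pi\beta$. Since the cap is a morphism, $\partial S'$ is the rotation of $(U_\pi^*\otimes1)\partial S$. Rotations on the right are handled in the same way. Part (2) is clear.

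(3) Let $T=S+S^*$, acting on $\gamma\oplus\beta$. Then $\|\partial T\|_2=\sqrt2\,\|\partial S\|_2$ is the distance between the self-adjoint operators $a=U(T_+\otimes1)U^*$ and $b=1\otimes T_-$. Expanding in eigenbases of $a$ and $b$ shows that $\||a|-|b|\|_2\leq\|a-b\|_2$. Finally, $D$ is a direct summand of $|T|$.
\end{proof}

\begin{lem}\label{lem:Expanding}
Let $(\rho_k)$ be $c$-expanding.
\begin{enumerate}[(1)]
\item For each $r$ and all large $k$, both $\gap(\gamma,\rho_k)$ and $\gap(\gamma,\bar\rho_k)$ are at least $c/2$ whenever $d(\gamma)\leq r$.
\item If $(\sigma_k)$ is $c$-expanding and $l(k)$ grows fast enough, then $(\sigma_k\rho_{l(k)})$ is $c$-expanding. If $\sigma$ is invertible, then $(\sigma\rho_k)$ is $c$-expanding.
\item There is an $\varepsilon>0$, depending only on $c$ and $X$, with the following property. If $\rho'_k$ is a connection on the same spaces as $\rho_k$ and $\|U_{\rho_k'}-U_{\rho_k}\|\leq\varepsilon$, then $(\rho_k')$ is $(c/2)$-expanding.
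\end{enumerate}
\end{lem}
\begin{proof}
(1) Given $S:\gamma\to\rho_k$ of norm one, rotate $D=(SS^*)^{1/2}$ to a map $\one\to\rho_k\bar\rho_k$. Its component in $\one$ has squared norm $\sum_\pm\Tr(D_\pm)^2/\Tr(1_{H_\pm})$. This tends to zero, because the rank of $D$ is bounded in terms of $r$. Hence $\sqrt2\,\|\partial S\|_2\geq c(1-o(1))$. For $\bar\rho_k$ use Lemma \ref{lem:Defect}(1).

(2) We have $(\sigma\rho)^\circ\cong\sigma^\circ\oplus\sigma\rho^\circ\bar\sigma$ and $\gap(\gamma,\sigma\rho^\circ\bar\sigma)=\gap(\bar\sigma\gamma\sigma,\rho^\circ)$.

(3) Write $U_\rho$ as a matrix of operators indexed by pairs of edges. The entries of $U_{\bar\rho}$ are the conjugates of these operators, rescaled by the weights. So $U_{\rho\bar\rho}$ changes by at most $C\varepsilon$ in operator norm, with $C$ depending only on $X$. The spaces underlying $\rho^\circ$ do not change.
\end{proof}

\subsection{Results on congruence quotients}

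The following standard consequence of spectral gap is our only source of expansion. Here $\|\cdot\|_2$ is the Hilbert-Schmidt norm.

\begin{lem}\label{lem:Group}
Let $\Gamma$ be $SL_3(\bbZ)^\ell$ or $PSL_2(\bbZ)$. For $p$ in an infinite set of primes, let $\theta_p$ be a finite dimensional unitary representation of $\Gamma$ which factors through reduction modulo $p$, and let $e_p$ be the projection onto its invariant vectors. Suppose that $\|D_p\|_2\leq1$, that $\rank D_p=o(p)$, and that $\|[D_p,\theta_p(s)]\|_2\to0$ for each $s\in\Gamma$. Then $\|D_p(1-e_p)\|_2\to0$.
\end{lem}
\begin{proof}
Let $D_p'$ be the orthogonal projection of $D_p$ to $\theta_p(\Gamma)'$. The representations of $\Gamma$ which factor through congruence quotients have a uniform spectral gap, by property (T) in the first case and by Selberg's theorem in the second \cite{Lub94}. So $\|D_p-D_p'\|_2\to0$.

Nontrivial irreducible representations of $SL_2(\bbF_p)$, and hence of $SL_3(\bbF_p)^\ell$, have dimension at least $(p-1)/2$. Each nonzero singular value of $D_p'(1-e_p)$ has at least this multiplicity, so $\|D_p'(1-e_p)\|^2\leq2/(p-1)$. Therefore
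\[
\|D_p'(1-e_p)\|_2^2=\langle D_p,D_p'(1-e_p)\rangle\leq\sqrt{\rank D_p}\,\|D'_p(1-e_p)\|\to0.\qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the main result}\label{sec:main}

\begin{defn}\label{defn:CutOut}
A subfactor planar algebra $\cP_\bullet\subset\cG_\bullet$ is \emph{cut out by expanders} if there is a $c>0$ with the following property. For every $j$ and every $y\in\cG_{j,+}\setminus\cP_{j,+}$ there is a $c$-expanding sequence $(\rho_k)$ such that $\cP_\bullet$ is flat for each $\rho_k$, and $\Phi_{\rho_k}(y)$ does not converge to $y$.
\end{defn}

\begin{thm}\label{thm:Criterion}
A subfactor planar algebra which is cut out by expanders is wild.
\end{thm}

Fix such a $\cP_\bullet$, and an ergodic measure preserving automorphism $\Delta$ of $I=[0,1]$.

\subsection{The subfactor $N_\Delta\subset M_\Delta$}

Consider the $c$-expanding sequences $(\rho_k)$ for which $\cP_\bullet$ is flat and $\Phi_{\rho_k}$ converges on every $\cG_{j,+}$. Let $\cS$ be the set of their limits. It is a semigroup by Lemma \ref{lem:Expanding}(2). By passing to subsequences in Definition \ref{defn:CutOut}, we see that its common fixed space in $\cG_{j,+}$ is $\cP_{j,+}$. Choose a countable subsemigroup $\cS_0$ with the same fixed spaces, and a sequence $(\Theta_n)$ in $\cS_0$ in which every finite word occurs infinitely often.

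We now choose connections $\rho_n$ and positive integers $a_n,b_n$ recursively. Write
\[
\lambda_n=\one^{\oplus a_n}\oplus\rho_n^{\oplus b_n},\qquad
\lambda_{m,n}=\lambda_{m+1}\cdots\lambda_n,\qquad t_n=\frac{b_nd(\rho_n)}{d(\lambda_n)},
\]
with $\lambda_{n,n}=\one$. By Lemma \ref{lem:Expanding}(1) we can arrange that
\begin{enumerate}[(a)]
\item $\cP_\bullet$ is flat for $\rho_n$, and $\|\Phi_{\rho_n}-\Theta_n\|\leq1/n$ on $\cG_{j,+}$ for $j\leq n$,
\item $\gap(\bar\lambda_{m,n-1}\lambda_{m,n-1},\beta)\geq c/2$ for $0\leq m<n$ and $\beta\in\{\rho_n,\bar\rho_n,\rho_n^\circ\}$, and
\item $|t_n-\frac13|\leq4^{-n}$.
\end{enumerate}
The case $m=n-1$ of (b) shows that $\rho_n$ is simple and nontrivial, so $\Mor(\lambda_n)=M_{a_n}\oplus M_{b_n}$. None of these choices involves $\Delta$.

Let $O$ be the $\{*\}$--$V_+$ space with all entries $\bbC$, and let $K_n$ be the space $H_+$ of $\lambda_{0,n}$. Put $A_{n,j}=\End(OK_nX^{[j]})$, with the normalized trace $\tau$ proportional to $\Tr$ and the corresponding norm $\|\cdot\|_\tau$. We include $A_{n,j}$ in $A_{n,j+1}$ by adding a strand on the right. We include $A_{n-1,j}$ in $A_{n,j}$ by adding a $\lambda_n$-strand on the right and pulling it through $X^{[j]}$. As usual, this is a grid of nondegenerate commuting squares, and for each $n$ the sequence $(A_{n,j})_j$ is a Jones tower with its Markov trace.

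Let $q_n\in A_{n,0}$ be the projection onto the summand $\rho_n^{\oplus b_n}$ of the last factor. It is a morphism, so it commutes with every $A_{n-1,j}$. We put $\hat A_{n,j}=A_{n,j}\otimes L^\infty(I)$, with the trace preserving inclusions
\begin{equation}\label{eq:Twist}
\hat A_{n-1,j}\to\hat A_{n,j},\qquad x\otimes f\mapsto x(1-q_n)\otimes f+xq_n\otimes(f\circ\Delta).
\end{equation}
These commute with the conditional expectations $\hat A_{n,j+1}\to\hat A_{n,j}$. They also preserve the Jones projections, and the Pimsner-Popa bases coming from $n=0$. So the tracial inductive limits $\hat A_{\infty,j}$ form a Jones tower of hyperfinite von Neumann algebras. We define
\[
N=N_\Delta=\hat A_{\infty,0},\qquad M=M_\Delta=\hat A_{\infty,1}.
\]
These algebras are generated by matrix units of the $A_{n,j}$ and a fixed countable family of functions in $\hat A_{0,0}$. The joint moments of these generators are continuous in $\Delta$, so the assignment is Borel.

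\begin{prop}\label{prop:Invariant}
The inclusion $N\subset M$ is a subfactor with standard invariant $\cP_\bullet$.
\end{prop}
\begin{proof}
By flatness, $\cP_{j,+}\subset A_{0,j}$ commutes with $N$. Conversely, let $y\in N'\cap\hat A_{\infty,j}$. Its expectation $y_n$ onto $\hat A_{n,j}$ lies in $\hat A_{n,0}'\cap\hat A_{n,j}=\cG_{j,+}\otimes L^\infty(I)$. We regard $(y_n)$ as a bounded sequence in the fixed Hilbert space $\cG_{j,+}\otimes L^2(I)$. With $Wf=f\circ\Delta^{-1}$, we have
\begin{equation}\label{eq:Martingale}
y_{n-1}=(1-t_n)y_n+t_n(\Phi_{\rho_n}\otimes W)y_n .
\end{equation}
Since $\Phi_{\rho_n}\otimes W$ is a contraction,
\[
t_n(1-t_n)\|y_n-(\Phi_{\rho_n}\otimes W)y_n\|^2\leq\|y_n\|^2-\|y_{n-1}\|^2 .
\]
The right side is summable. Hence $y_n-y_{n-1}\to0$, and by (a) also $y_n-(\Theta_n\otimes W)y_n\to0$.

Choose $\Psi_1,\dots,\Psi_s\in\cS_0$ with common fixed space $\cP_{j,+}$. The word $\Psi_1,\Psi_1^2,\dots,\Psi_s,\Psi_s^2$ begins at infinitely many positions $n$. Along these, $y_n$ is asymptotically fixed by both $\Psi_i\otimes W$ and $\Psi_i^2\otimes W$, and so by $\Psi_i\otimes1$. Thus the component of $y_n$ orthogonal to $\cP_{j,+}\otimes L^2(I)$ tends to zero along a subsequence. A contraction fixing $\cP_{j,+}$ preserves its orthogonal complement, so by \eqref{eq:Martingale} the norm of this component is nondecreasing in $n$. It is therefore zero.

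Now \eqref{eq:Martingale} gives $y_m=\prod_{m<i\leq n}(1-t_i+t_iW)\,y_n$. By ergodicity and the spectral theorem, the adjoints of these products tend strongly to zero on $L^2(I)\ominus\bbC$ as $n\to\infty$. So $y_m$ lies in $\cP_{j,+}\otimes1$, and it does not depend on $m$.

We have shown that $N'\cap\hat A_{\infty,j}=\cP_{j,+}$. An element of $\cP_{j,+}$ commutes with $M$ exactly when it lies in $1_X\otimes\cG_{j-1,-}$. Closing off the first strand shows that it then lies in $1_X\otimes\cP_{j-1,-}$. In particular $N$ and $M$ are factors. These identifications respect inclusions, traces and Jones projections, so the standard invariant is $\cP_\bullet$.
\end{proof}

\subsection{Spectral gap}

Let $R_m=A_{m,1}'\cap N$, where $A_{m,1}$ stands for $A_{m,1}\otimes1\subset M$.

\begin{prop}\label{prop:Gap}
The algebra $R_m$ is generated by the increasing sequence
\[
R_{m,n}=\Mor(\lambda_{m+1})\otimes\cdots\otimes\Mor(\lambda_n)\otimes L^\infty(I)\subset\hat A_{n,0}\qquad(n\geq m).
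\]
There is a constant $C_m$ such that every $x\in N$ satisfies
\[
\|x-E_{R_m}(x)\|_\tau\leq C_m\sup\big\{\|[x,u]\|_\tau: u\in A_{m,1}\text{ unitary}\big\}.
\]
\end{prop}
\begin{proof}
We claim that there is a $c'>0$, independent of $n$, such that
\begin{equation}\label{eq:Poincare}
\|\partial T\|_2\geq c'\dist\big(T,\Mor(\lambda_{m+1})\otimes\cdots\otimes\Mor(\lambda_n)\big)
\end{equation}
for every map $T:\lambda_{m,n}\to\lambda_{m,n}$. For $n=m$ this holds with some $c'\leq c/2$, as $\Mor(\one)=\bbC$. For $n>m$, rotate $T$ to a map $\lambda_{m,n-1}\to\lambda_{m,n-1}\lambda_n\bar\lambda_n$. The connection $\lambda_n\bar\lambda_n$ is a direct sum of copies of $\one$, $\rho_n$, $\bar\rho_n$ and $\rho_n^\circ$, and by Lemma \ref{lem:Defect} we may treat the components of $T$ separately. A component in a copy of $\one$ has the form $T'\otimes e$ with $e\in\Mor(\lambda_n)$, and the inductive hypothesis applies to $T'$. The other components have defect at least $c/2$ times their norm, by (b). This proves \eqref{eq:Poincare}.

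Let $x\in A_{n,0}$, and let $x_+$ and $x_-$ be its averages under conjugation by the unitary groups of $A_{m,0}$ and $A_{m,1}$. Writing $U$ for the unitary of $\lambda_{m,n}$, we have
\[
x_+=1_{OK_m}\otimes T_+,\qquad x_-=1_{OK_m}\otimes U^*(1_X\otimes T_-)U
\]
for some map $T$. Inside $A_{n,1}$ we have $x_+-x_-=1\otimes U^*\partial T$, and
\[
\|x-x_-\|_\tau^2=\|x-x_+\|_\tau^2+\|x_+-x_-\|_\tau^2 .
\]
On elements $1_{OK_m}\otimes z$, the norm $\|\cdot\|_\tau$ is equivalent to $d(\lambda_{m,n})^{-1/2}\|z\|_2$, with constants independent of $n$. So \eqref{eq:Poincare} bounds the distance from $x$ to $\bigotimes_i\Mor(\lambda_i)$ by $C_m\|x-x_-\|_\tau$.

This is an inequality between linear maps of Hilbert spaces, so it survives tensoring with $L^2(I)$. Thus $\dist(x,R_{m,n})\leq C_m\|x-x_-\|_\tau$ for all $x\in\hat A_{n,0}$. Since $R_{m,n}\subset R_m$, both assertions follow on letting $n\to\infty$.
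\end{proof}

The centres of the $R_{m,n}$ increase with $n$, so they generate the centre $\cZ_m$ of $R_m$. Thus $\cZ_0=L^\infty(\Omega)$, where $\Omega=\{0,1\}^\bbN\times I$. Here $q_n$ is the coordinate $x_n$, and $I$ corresponds to $L^\infty(I)\subset\hat A_{0,0}$. The measure is a product measure, in which $x_n=1$ has probability $t_n$. By \eqref{eq:Twist}, $\cZ_m\subset\cZ_0$ consists of the functions of
\[
\phi_m(x,y)=\big((x_n)_{n>m},\ \Delta^{-(x_1+\dots+x_m)}y\big).
\]
Since $\cZ_m$ contains $L^\infty(I)\subset\hat A_{m,0}$, the algebra $R_m$ commutes with all of $\hat A_{m,1}$.

Let $\cR_\Delta$ be the equivalence relation on $\Omega$ which relates $\omega$ and $\omega'$ when $\phi_m(\omega)=\phi_m(\omega')$ for some $m$. It is nonsingular, and its classes are countable.

\subsection{Recovering $\Delta$}

\begin{prop}\label{prop:OE}
Suppose the subfactors attached to $\Delta$ and $\tilde\Delta$ are isomorphic. Then $\cR_\Delta$ and $\cR_{\tilde\Delta}$ have isomorphic restrictions to sets of positive measure.
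\end{prop}
\begin{proof}
Identify the two subfactors, and mark the objects attached to $\tilde\Delta$ with a tilde. Write $P\subset_\varepsilon Q$ if every contraction in $P$ is within $\varepsilon$ of $Q$ in $\|\cdot\|_\tau$.

Fix $l$. The unitary group of $\tilde A_{l,1}$ is compact, so it is approximated uniformly by $\hat A_{m,1}$ as $m\to\infty$. As $R_m$ commutes with $\hat A_{m,1}$, Proposition \ref{prop:Gap} gives $R_m\subset_\varepsilon\tilde R_l$ for all large $m$. The same holds with the two sides exchanged.

Next we pass to the centres. Given $l$ and $\varepsilon$, choose $l'\geq l$ with $\tilde R_{l'}\subset_\varepsilon R_0$, and then $m$ with $R_m\subset_\varepsilon\tilde R_{l'}$. A contraction $z\in\cZ_m$ commutes with $R_0$, so $\|[z,w]\|_\tau\leq2\varepsilon$ for every unitary $w\in\tilde R_{l'}$. Hence $z$ is within $2\varepsilon$ of $\tilde R_{l'}'\cap N$. The expectation onto $\tilde R_{l'}$ maps this commutant into $\tilde\cZ_{l'}\subset\tilde\cZ_l$, and it moves $z$ by at most $\varepsilon$. Therefore
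\begin{equation}\label{eq:Near}
\cZ_m\subset_{3\varepsilon}\tilde\cZ_l .
\end{equation}

Left multiplication by $\cZ_0$ commutes with right multiplication by $\tilde\cZ_0$ on $L^2(N)$. So there is a probability measure $\nu$ on $\Omega\times\tilde\Omega$ with $\int f\otimes g\,d\nu=\tau(fg)$, and its marginals are the given measures. For fixed $l$, let $\nu_b$ be the conditional law of $\omega$ given $\tilde\phi_l(\tilde\omega)=b$. Then $E_{\tilde\cZ_l}(f)(b)=\int f\,d\nu_b$ for $f\in\cZ_0$.

Take a finite partition $\{F_i\}$ of $\Omega$ which is measurable with respect to $\phi_m$. Apply \eqref{eq:Near} to the unitaries $\sum\pm1_{F_i}$ and average over the signs. This gives $\int\sum_i\nu_b(F_i)^2\,db\geq1-9\varepsilon^2$. Refining the partition, we obtain
\[
\int(\nu_b\otimes\nu_b)\{(\omega,\omega'):\phi_m(\omega)=\phi_m(\omega')\}\,db\geq1-9\varepsilon^2 .
\]
As $\varepsilon$ is arbitrary, almost every $\nu_b$ is carried by a single class of $\cR_\Delta$. Choose an atom $h_l(b)$ of $\nu_b$ in a Borel way. Then $\omega$ is equivalent to $h_l(\tilde\phi_l(\tilde\omega))$ for $\nu$-almost all $(\omega,\tilde\omega)$.

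Do this for all $l$, and also with the two sides exchanged. We get a $\nu$-conull Borel set $\Sigma$ such that any two of its points $(\omega,\tilde\omega)$ and $(\omega',\tilde\omega')$ satisfy
\[
(\omega,\omega')\in\cR_\Delta\iff(\tilde\omega,\tilde\omega')\in\cR_{\tilde\Delta}.
\]
In particular $\Sigma$ has countable sections in both directions. By the Lusin-Novikov theorem it is a countable union of graphs of Borel injections, and one of these graphs has positive measure. The marginals of $\nu$ restricted to that graph are absolutely continuous. On the part where both densities are positive, the injection preserves the measure class, and it is the required isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Criterion}]
Conjugate automorphisms clearly give isomorphic subfactors. For the converse we use the associated flow of an ergodic nonsingular equivalence relation \cite{Kri76}. This is the translation action of $\bbR$ on the ergodic components of the Maharam extension. It depends only on the measure class, and it is unchanged by restriction to a set of positive measure.

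By (c) and Kakutani's theorem, we may compute as if $t_n=\frac13$ for all $n$. If $x$ and $x'$ differ in finitely many places and $s=\sum(x'_n-x_n)$, the Maharam extension of $\cR_\Delta$ relates
\[
(x,y,u)\quad\text{and}\quad(x',\Delta^sy,u+s\log2)\qquad\text{in }\Omega\times\bbR .
\]
An invariant function is unchanged by finite permutations of the coordinates of $x$. By the Hewitt-Savage law it does not depend on $x$. So the invariant functions are the functions on $I\times\bbR$ which are invariant under $(y,u)\mapsto(\Delta y,u+\log2)$. In particular $\cR_\Delta$ is ergodic.

On the fundamental domain $I\times[0,\log2)$, the flow at time $-\log2$ is $\Delta\times\mathrm{id}$. All of its ergodic components are conjugate to $\Delta$. So the flow determines $\Delta$ up to conjugacy, and Propositions \ref{prop:Invariant} and \ref{prop:OE} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
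The free products in (1) are cut out by expanders by Theorem \ref{thm:Free}. The Temperley-Lieb planar algebras in (2) are cut out by expanders by Propositions \ref{prop:Golden} and \ref{prop:Integer}. Now apply Theorem \ref{thm:Criterion}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Expanders for free products}\label{sec:Free}

Throughout this section, $\cP^1_\bullet$ and $\cP^2_\bullet$ are as in Theorem \ref{thm:Main}(1).

\subsection{Twisted connections}

Realize the two planar algebras by subfactors $Q_1\subset P_1$ and $P_2\subset Q_2$. Let $\cC_i$ be the resulting fusion category of $P_i$--$P_i$ bimodules, $V_i$ its set of simple objects, and $W_i$ the set of simple $P_i$--$Q_i$ bimodules. We weight these sets by the quantum dimensions. Right multiplication by the generating bimodules gives a $W_1$--$V_1$ space $Y_1$ and a $V_2$--$W_2$ space $Y_2$, whose graphs are principal graphs. Left multiplication by $\alpha\in\cC_i$ gives a connection $\kappa_i(\alpha)$ on $Y_i$. Its spaces have entries $\Hom(v',\alpha\otimes v)$, and its unitary is the associator.

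The following is Ocneanu's description of a finite depth subfactor by its flat connection; see \cite{EK98}, \cite{AH99} and \cite[Theorem 1.2]{MP14}.

\begin{fact}\label{fact:Flat}
The functor $\kappa_i$ is fully faithful. It preserves direct sums and conjugates, and it reverses products. The elements of the graph planar algebra of $Y_i$ which are flat for all $\kappa_i(\alpha)$ form a copy of $\cP^i_\bullet$.
\end{fact}

Let $\cC=\cC_1\boxtimes\cC_2$, and put
\[
V_+=W_1\times V_2,\qquad V=V_1\times V_2,\qquad V_-=V_1\times W_2 ,
\]
with the product weights. Then $X_1=Y_1\boxtimes\one$ is a $V_+$--$V$ space and $X_2=\one\boxtimes Y_2$ is a $V$--$V_-$ space. We take $X=X_1X_2=Y_1\boxtimes Y_2$. Its graph planar algebra $\cG_\bullet$ contains $\cP^1_\bullet\otimes\cP^2_\bullet$. The free product $\cP^1_\bullet*\cP^2_\bullet$ of Bisch and Jones is the subalgebra spanned by diagrams in which $X_1$-strands with labels from $\cP^1_\bullet$ do not cross $X_2$-strands with labels from $\cP^2_\bullet$.

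For $\alpha=\alpha_1\boxtimes\alpha_2$, the connections $\kappa_1(\alpha_1)$ and $\kappa_2(\alpha_2)$ provide spaces $H_+,H,H_-$ over $V_+,V,V_-$, and biunitaries
\[
U_1:H_+X_1\to X_1H,\qquad U_2:HX_2\to X_2H_- .
\]
We extend this to all $\alpha\in\cC$ by direct sums. We call $H=H(\alpha)$ the \emph{middle space}, and $U_1,U_2$ the two \emph{halves}.

\begin{defn}
For a unitary $g\in\End(H(\alpha))$, the \emph{twisted connection} $\kappa(\alpha,g)$ on $X$ has spaces $H_\pm$ and unitary $(1\otimes U_2)(1\otimes g\otimes1)(U_1\otimes1)$.
\end{defn}

The twist replaces the second half by the isomorphic biunitary $U_2(g\otimes1)$. So $\cP^1_\bullet*\cP^2_\bullet$ is flat for every twisted connection. For the same reason, products and conjugates of twisted connections are twisted connections, with twists $g\otimes g'$ and $\bar g$.

\begin{lem}\label{lem:Separate}
An element $y\in\cG_{j,+}$ which is flat for every twisted connection lies in $\cP^1_\bullet*\cP^2_\bullet$.
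\end{lem}
\begin{proof}
For $\gamma$ in $\cC_1$ or $\cC_2$, let $R(\gamma)$ be the $V$--$V$ space with entries $\Hom(v',v\otimes\gamma)$. Both $\bar X_1X_1$ and $X_2\bar X_2$ have this form. We may assume $j\geq1$, and rotate $y$ to a map $\one\to(X_2\bar X_2\bar X_1X_1)^j$.

Split each factor into simple objects, delete the units, fuse neighbours from the same category, and repeat. This decomposes the target into words $R(\gamma_1)\cdots R(\gamma_l)$, where the $\gamma_i$ are nontrivial simple objects taken alternately from the two categories. The isometries in this decomposition are non-crossing diagrams with labels from $\cP^1_\bullet$ and $\cP^2_\bullet$, so each component of $y$ is flat. A flat component in an empty word is a constant function on $V$, and it contributes an element of the free product. It remains to show that a flat map $\one\to R(\gamma_1)\cdots R(\gamma_l)$ is zero when $l\geq1$.

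Let $\alpha_k=\bigoplus_{\beta\in V}\beta^{\oplus\lfloor kd(\beta)\rfloor}$ and $H=H(\alpha_k)$. Then $\dim H_{vv'}\sim k\,d(v)d(v')$. Let $\cD$ be the algebra spanned by the projections onto the $H_{vv'}$. Write the untwisted crossing $HR(\gamma)\to R(\gamma)H$ as a matrix of contractions $u_{ef}$ on the Hilbert space $H$, indexed by homogeneous orthonormal basis vectors $e,f$ of $R(\gamma)$. Each $u_{ef}$ maps one entry of $H$ to one entry of $H$, and these entries differ unless $e$ and $f$ are both loops.

For loops, the normalized traces $\tr(u_{ef})$ are the matrix coefficients of the encircling map $\Phi$ on $\Hom(\one,R(\gamma))$, up to factors bounded above and below. As $k\to\infty$, this map converges to the average of the $\Phi_{\kappa(\beta,1)}$ with weights $d(\beta)^2$. That average absorbs every $\Phi_{\kappa(\beta,1)}$, so its range consists of flat elements. If $\gamma$ is simple and nontrivial, it is zero by Fact \ref{fact:Flat}. Hence $E_\cD(u_{ef})\to0$ for all $e,f$.

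Twisting by $g$ replaces $u_{ef}$ by $g^*u_{ef}g$ when $\gamma\in\cC_2$, and leaves it alone when $\gamma\in\cC_1$. So the matrix coefficients of $\Phi_{\kappa(\alpha_k,g)}$ on $\Hom(\one,R(\gamma_1)\cdots R(\gamma_l))$ are bounded multiples of normalized traces of words $\cdots u\,g^*u'g\,u''\cdots$. Let $g$ be a Haar random unitary in $\cD'=\End(H)$. Brown, Dykema and Jung show that if bounded deterministic matrices in $\ker E_\cD$ alternate with $g^{\pm1}$ in a word, then its expected normalized trace tends to zero \cite[Corollary 3.4 and Remark 3.5]{BDJ08}. Thus the expectation of $\Phi_{\kappa(\alpha_k,g)}$ tends to zero on this space. A flat map is fixed by all these operators, so it is zero.
\end{proof}

\subsection{An expanding twist}\label{sec:Twist}

Let $\alpha=\alpha_1\boxtimes\alpha_2$ be simple, with middle space $H=H_1\boxtimes H_2$. Put $B_i=\End(H_i)$, and
\[
\cW=(B_1\ominus\bbC1)\otimes(B_2\ominus\bbC1)\subset\End(H).
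\]
We call $\alpha$ \emph{admissible} if $\dim\cW\geq2$.

\begin{prop}\label{prop:Twist}
If $\alpha$ is admissible, there is a sequence of twisted connections $\kappa(\alpha^{\oplus n},g)$ which is $c$-expanding for some $c>0$.
\end{prop}

We first define the twists. The \emph{row} of $v\in V$ is the subspace $\bigoplus_{v'}H_{vv'}$ of $H$.

\begin{lem}\label{lem:h}
There are invertible self-adjoint $h_1,h_2\in\cW$ with $\Tr(h_1h_2)=0$, such that the spectrum of $h_1$ on the row of the unit object is disjoint from its spectrum on the other rows.
\end{lem}
\begin{proof}
Let $w_i$ be the global dimension of $\cC_i$. Then $w_i\geq2$, with equality only at index $2$, so $(w_1-1)(w_2-1)>1$. The projection $f_i\in B_i$ onto the row of the unit has normalized trace $1/w_i$. So $h_0=(f_1-1/w_1)\otimes(f_2-1/w_2)$ is an invertible element of $\cW$. It acts by $(w_1-1)(w_2-1)/w_1w_2$ on the row of the unit, and by smaller scalars on the other rows.

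Choose a real plane of self-adjoint elements of $\cW$ through $h_0$. The determinant vanishes on only finitely many lines in this plane. A small generic rotation of an orthogonal basis starting with $h_0$ gives $h_1,h_2$.
\end{proof}

Let $s_1,\dots,s_r$ generate $SL_3(\bbZ)$, and put $\ell=r+3$. For each prime $p$, choose a nontrivial irreducible unitary representation $\pi_p$ of $SL_3(\bbF_p)$ on a space $L_p$. Put $n=n_p=\ell\dim L_p$, so that $M_n=M_\ell\otimes B(L_p)$. For a unitary $u$ on $L_p$ and $a\neq b$, let
\[
J_{ab}(u)=e_{ab}\otimes u-e_{ba}\otimes u^*\in M_n .
\]
Put $u_{3,3+i}=\pi_p(s_i)$ for $1\leq i\leq r$, and $u_{ab}=1$ for all other $a<b$. Choose real numbers $\xi_1,\dots,\xi_\ell$ which are linearly independent over the field generated by the eigenvalues of $h_1$. Define self-adjoint elements of $\cW\otimes M_n$ by
\[
x_1=h_1\otimes\sum_a\xi_ae_{aa}\otimes1,\qquad x_2=h_2\otimes i\sum_{a<b}J_{ab}(u_{ab}).
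\]
Their norms are bounded independently of $p$. Our connections will be
\[
\rho_p=\kappa\big(\alpha^{\oplus n},\,e^{i\zeta(x_1+\eta x_2)}\big),
\]
where first $\eta>0$ and then $\zeta>0$ are chosen small, independently of $p$.

The middle space of $\rho_p\bar\rho_p$ is $\cK_p=H\bar H\otimes M_n$, where $M_n$ is regarded as a Hilbert space. An element $x\in\End(H)\otimes M_n$ acts on $\cK_p$ by
\[
\ad x=x\otimes1-1\otimes x^t,
\]
where $x^t$ is the transpose acting on the conjugate space. The map $\ad$ is a homomorphism of Lie algebras. Put $Z_1=\ad x_1$, $Z_2=\ad x_2$ and $Z=Z_1+\eta Z_2$. Then the twist of $\rho_p\bar\rho_p$ is $e^{i\zeta Z}$.

Let $F_i\subset\End(H_i\bar H_i)$ be the image of $\Mor(\kappa_i(\alpha_i)\overline{\kappa_i(\alpha_i)})$, and put
\[
\cF_1=F_1\otimes\End(H_2\bar H_2),\qquad\cF_2=\End(H_1\bar H_1)\otimes F_2,\qquad\cF=\cF_1\cap\cF_2=F_1\otimes F_2 .
\]
Let $\cE_1,\cE_2,\cE\subset\End(\cK_p)$ be the tensor products of these algebras with the algebra of all operators on $M_n$. Thus $\cE_i$ consists of the middle components of the morphisms of the $i$th untwisted half of $\rho_p\bar\rho_p$.

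\begin{lem}\label{lem:Orthogonal}
We have $Z_1,Z_2\perp\cE_1+\cE_2$, and $[Z_1,Z_2]\perp\cE$.
\end{lem}
\begin{proof}
Partial traces of morphisms are morphisms, and $\kappa_i(\alpha_i)$ is simple. So both partial traces of an element of $F_i$ are scalars. It follows that $h\otimes1$ and $1\otimes h^t$ are orthogonal to $\cF_1+\cF_2$ when $h\in\cW$, and to $\cF$ when $\Tr(h)=0$. The first statement is now clear. For the second, $[Z_1,Z_2]=\ad[x_1,x_2]$, and $[x_1,x_2]$ lies in $h_1h_2\otimes M_n+h_2h_1\otimes M_n$.
\end{proof}

\begin{defn}
A \emph{test operator} is a positive $D\in\End(\cK_p)$ with $\|D\|_2=1$ and rank at most $\sqrt p$, which vanishes on the range of the cup.
\end{defn}

The next lemma is where property (T) enters. It is proved in Appendix \ref{sec:Appendix}.

\begin{lem}\label{lem:Separately}
There is a $c_1>0$ such that, for all large $p$, every test operator satisfies
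\[
\dist(D,\cE)+\|[Z_1,D]\|_2+\|[Z_2,D]\|_2\geq c_1 .
\]
\end{lem}

We merge these three conditions in two steps. In the rest of this subsection, $C$ denotes constants which are independent of $p$, of $D$, and of the small parameter being chosen. We repeatedly use the following observation. If $T$ is a fixed linear map of finite dimensional Hilbert spaces, then $\dist(v,\ker(T\otimes1))\leq C\|(T\otimes1)v\|$, whatever the size of the second tensor factor.

\begin{lem}\label{lem:FirstScale}
There are $\eta,c_2>0$ such that, for all large $p$, every test operator satisfies
\[
\dist(D,\cE)+\|[Z,D]\|_2\geq c_2 .
\]
\end{lem}
\begin{proof}
Let $0<\eta\leq1$, and call the left side $\varepsilon$. Let $D'$ and $D''$ be the orthogonal projections of $D$ to $\cE$ and to $\cE\cap\{Z_1\}'$. Then $\|[Z,D']\|_2\leq C\varepsilon$, so $\|[Z_1,D']\|_2\leq C(\varepsilon+\eta)$. As $x_1$ does not involve $L_p$, the observation gives $\|D'-D''\|_2\leq C(\varepsilon+\eta)$. Now write
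\[
[Z,D']=[Z_1,D'-D'']+\eta[Z_2,D'']+\eta[Z_2,D'-D''].
\]
The first two terms on the right are orthogonal. Indeed, since $[Z_1,D'']=0$, we have
\[
\langle[Z_1,D'-D''],[Z_2,D'']\rangle=\langle D'-D'',[[Z_1,Z_2],D'']\rangle ,
\]
and this vanishes by Lemma \ref{lem:Orthogonal}, because $\cE^\perp$ is an $\cE$-bimodule. So $\eta\|[Z_2,D'']\|_2\leq C\varepsilon+C\eta(\varepsilon+\eta)$. Lemma \ref{lem:Separately} now gives $c_1\leq C(\eta+\varepsilon/\eta)$. If we fix $\eta\leq c_1/2C$, then $\varepsilon\geq\eta c_1/2C$.
\end{proof}

\begin{lem}\label{lem:SecondScale}
With $\eta$ fixed as above, there are $\zeta,c_3>0$ such that, for all large $p$, every test operator satisfies
\[
\dist(D,\cE_1)+\dist(e^{i\zeta Z}De^{-i\zeta Z},\cE_2)\geq c_3 .
\]
\end{lem}
\begin{proof}
Let $0<\zeta\leq1$, and call the left side $\varepsilon$. Then $\dist(D,\cE_2)\leq\varepsilon+C\zeta$. By the observation, the projection $D'$ of $D$ to $\cE=\cE_1\cap\cE_2$ satisfies $\|D-D'\|_2\leq C(\varepsilon+\zeta)$. Hence
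\[
\big\|e^{i\zeta Z}De^{-i\zeta Z}-D-i\zeta[Z,D']\big\|_2\leq C\zeta(\varepsilon+\zeta).
\]
The difference of the first two terms is within $\varepsilon$ of $\cE_1+\cE_2$. The third term is orthogonal to this $\cE$-bimodule, by Lemma \ref{lem:Orthogonal}. So $\zeta\|[Z,D']\|_2\leq\varepsilon+C\zeta(\varepsilon+\zeta)$. Lemma \ref{lem:FirstScale} gives $c_2\leq C(\zeta+\varepsilon/\zeta)$, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Twist}]
Clearly $d(\rho_p)\to\infty$. Let $S:\gamma\to\rho_p^\circ$ have norm one, and put $\varepsilon=\|\partial S\|_2$. Regard $(SS^*)^{1/2}=(D_+,D_-)$ as a map on $\rho_p\bar\rho_p$. Let $U_1,U_2$ be the untwisted halves of $\rho_p\bar\rho_p$, let $G=e^{i\zeta Z}$, and put
\[
a=U_1(D_+\otimes1)U_1^*,\qquad b=(G^*\otimes1)U_2^*(1\otimes D_-)U_2(G\otimes1).
\]
These act on $X_1\cK_p$ and $\cK_pX_2$ respectively. Lemma \ref{lem:Defect}(3) says that $\|a\otimes1-1\otimes b\|_2\leq\sqrt2\,\varepsilon$.

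Let $D\in\End(\cK_p)$ be the normalized partial trace of $a$ over $X_1$. This partial trace is a conditional expectation, so
\[
\|a-1\otimes D\|_2\leq C\varepsilon,\qquad\|D\otimes1-b\|_2\leq C\varepsilon .
\]
Thus $(D_+,D)$ and $(GDG^*,D_-)$ have defect at most $C\varepsilon$ for the two untwisted halves. By the observation,
\[
\dist(D,\cE_1)+\dist(GDG^*,\cE_2)\leq C\varepsilon .
\]
The norms of $D_+$, $D$ and $D_-$ differ by at most $C\varepsilon$, so $\|D\|_2\geq\frac12$ if $\varepsilon$ is small. Moreover $D$ is positive, vanishes on the range of the cup, and has rank at most $Cd(\gamma)$. So $D/\|D\|_2$ is a test operator once $p$ is large compared with $d(\gamma)$. Lemma \ref{lem:SecondScale} then bounds $\varepsilon$ below by a positive constant which depends on neither $\gamma$ nor $p$.
\end{proof}

\begin{remark}
For $A_3*A_3$ we have $\dim\cW=1$ for every $\alpha$, so the construction cannot start. For $A_3*A_4$, take $\alpha_2$ to be the nontrivial simple object. Then $B_1=\bbC^2$ and $B_2=\bbC^3$, so $\dim\cW=2$.
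\end{remark}

\subsection{Cutting out the free product}

The twists of Proposition \ref{prop:Twist} expand, and those of Lemma \ref{lem:Separate} detect the free product. We obtain both properties at once by analytic continuation.

\begin{thm}\label{thm:Free}
The planar algebra $\cP^1_\bullet*\cP^2_\bullet\subset\cG_\bullet$ is cut out by expanders.
\end{thm}
\begin{proof}
There are finitely many admissible objects, so one constant $c$ works for all of them in Proposition \ref{prop:Twist}.

Every simple object $\alpha$ is contained in a product of admissible ones. Indeed, $\dim B_i\geq|V_i|\geq2$, and the first inequality is strict if $\alpha_i$ is not invertible. So $\alpha$ is admissible unless both categories have rank $2$ and both $\alpha_i$ are invertible. In that case one of the categories, say $\cC_2$, has a non-invertible simple object $\gamma=\bar\gamma$, because the indices are not both $2$. Then $\alpha=\alpha_1\boxtimes\one$ is contained in $(\alpha_1\boxtimes\gamma)\otimes(\one\boxtimes\gamma)$.

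Let $y\in\cG_{j,+}$ lie outside the free product. By Lemma \ref{lem:Separate} it fails to be flat for some $\kappa(\beta,g)$. Consider the universal grading of $\cC$. Its trivial component $\cC_{\rm ad}$ is generated by the summands of the objects $v\otimes\bar v$ with $v\in V$ \cite{GN08}. Each entry of $H(\beta)$ involves only one homogeneous component of $\beta$, so $\kappa(\beta,g)$ splits according to the degree. We may therefore assume that $\beta$ is homogeneous.

A high power of $\bigotimes_vv\otimes\bar v$ contains every simple object of $\cC_{\rm ad}$. Its product with one simple summand of $\beta$ therefore contains all the others. So $\beta\subset\omega^{\oplus r}$ for some $r$ and some product $\omega$ of admissible objects. By Proposition \ref{prop:Twist} and Lemma \ref{lem:Expanding}(2), there is a $c$-expanding sequence $\kappa(\omega^{\oplus n_k},g_k)$.

Let $g_k'$ be the twist of $\omega^{\oplus n_k}$ which equals $g$ on each of $\lfloor n_k/r\rfloor$ copies of $\beta$, and equals $1$ on their complement. Write $g_k'=e^{iz_k}g_k$, with $z_k$ self-adjoint and $\|z_k\|\leq\pi$. Put
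\[
\rho_{k,t}=\kappa(\omega^{\oplus n_k},e^{itz_k}g_k),\qquad f_k(t)=\langle\Phi_{\rho_{k,t}}(y),y\rangle .
\]
Each $f_k(t)$ is a sum of a bounded number of bounded multiples of normalized traces of words of bounded length, whose letters are contractions and $e^{\pm itz_k}$. So the $f_k$ extend to a locally bounded family of entire functions. After passing to a subsequence, they converge to an entire function $f$.

The operator $\Phi_{\rho_{k,1}}$ is an average of contractions, in which the weight of $\Phi_{\kappa(\beta,g)}$ stays bounded below. Since $y$ is not flat for $\kappa(\beta,g)$, we get $\operatorname{Re}f(1)<\|y\|_2^2$. Hence there are arbitrarily small real $t$ with $f(t)\neq\|y\|_2^2$, and for these $\Phi_{\rho_{k,t}}(y)$ does not converge to $y$. If $t$ is small enough, $(\rho_{k,t})_k$ is $(c/2)$-expanding by Lemma \ref{lem:Expanding}(3). The constant $c/2$ does not depend on $y$.
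\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Expanders for $A_\infty$}\label{sec:TL}

By Lemma \ref{lem:Expanding}(2), an expanding sequence can be multiplied by an automorphism of the graph without changing its constant. We use this to reduce the flat part to Temperley-Lieb.

\subsection{Index $3+\sqrt5$}

\begin{prop}\label{prop:Golden}
The Temperley-Lieb planar algebra of index $3+\sqrt5$ is cut out by expanders.
\end{prop}
\begin{proof}
We use the graph $X$ of Section \ref{sec:Free} for $A_3*A_4$. Here $W_1$ is a point, $V_1=\{1,\psi\}$, and $Y_2$ is a path $1-w-v-w'$ with $V_2=\{1,v\}$. So $X$ is a square with two leaves $(1,w')$ and $(\psi,w')$ attached at one corner. Let $\sigma$ exchange the leaves and fix the square. Let $\cP_\bullet$ consist of the elements of $A_3*A_4$ fixed by $\sigma$. It is an irreducible subfactor planar algebra.

If $y\notin A_3*A_4$, then Theorem \ref{thm:Free} provides an expanding sequence $(\rho_k)$ for $y$. If $y$ lies in $A_3*A_4$ but not in $\cP_\bullet$, then for any such sequence we have $\Phi_{\sigma\rho_k}(y)=\Phi_\sigma(y)\neq y$. So $\cP_\bullet$ is cut out by expanders. By Theorem \ref{thm:Criterion} and Popa's theorem, it has infinite depth.

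The 2-box spaces of $A_3*A_4$ have dimension $3$. One of them contains the projection of $\bar XX=\bar X_2\bar X_1X_1X_2$ onto $\bar X_2X_2$. This projection is nonzero in the entry $((1,w),(1,w'))$ and zero in the entry $((1,w),(\psi,w'))$, so $\sigma$ does not fix it. Hence $\dim\cP_{2,\pm}=2$. By \cite{AMP23}, the only irreducible subfactor planar algebras of infinite depth at this index are $A_3*A_4$, its dual, and Temperley-Lieb. So $\cP_\bullet$ is Temperley-Lieb.
\end{proof}

\subsection{Integer indices}

\begin{prop}\label{prop:Integer}
For each integer $n\geq5$, the Temperley-Lieb planar algebra of index $n$ is cut out by expanders.
\end{prop}
\begin{proof}
Let $X$ be the star with $V_+=\{*\}$ and $V_-=\{1,\dots,n\}$. A connection on $X$ is the same thing as a magic unitary on $H_+$, that is, an $n\times n$ matrix of projections $P_{ik}$ whose rows and columns sum to $1$. The entries of $H_-$ are the ranges of the $P_{ik}$. We have $\cG_{j,+}\cong(\bbC^n)^{\otimes j}$, and with a suitable ordering of the factors, $\Phi_\rho$ has matrix coefficients $\tr(P_{i_1k_1}\cdots P_{i_jk_j})$. The Temperley-Lieb elements are exactly the vectors invariant under the quantum permutation group $S_n^+$ \cite{Ban99}.

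Let $\pi$ be a finite dimensional unitary representation of $\Gamma=PSL_2(\bbZ)=\bbZ/2*\bbZ/3$. The spectral projections of the two generators form circulant magic unitaries of sizes $2$ and $3$. Their block sum with an identity matrix of size $n-5$ is a connection $\rho(\pi)$. The assignment $\pi\mapsto\rho(\pi)$ respects sums, products and conjugates. It comes from the usual embedding of the dual $\hat\Gamma$ in $S_5^+\subset S_n^+$.

Let $\pi_p$ be the irreducible representation of $PSL_2(\bbF_p)$ on $\ell^2(\mathbb P^1(\bbF_p))\ominus\bbC$, and put $\rho_p=\rho(\pi_p)$. Then $\rho_p^\circ=\rho(\theta_p)$, where $\theta_p=(\pi_p\otimes\bar\pi_p)\ominus1$ has no invariant vectors. Suppose that $(\rho_p)$ is not $c$-expanding for any $c$. By Lemma \ref{lem:Defect}(3), along a subsequence there are maps $D:\rho_p^\circ\to\rho_p^\circ$ of norm one and rank at most $\sqrt p$ whose defects tend to zero. Then $\|D_+\|_2^2\to\frac12$, and $D_+$ asymptotically commutes with all the $P_{ik}$, hence with each $\theta_p(s)$. This contradicts Lemma \ref{lem:Group}. So there is a $c$ such that $(\sigma\rho_p)$ is $c$-expanding for every $\sigma\in S_n$.

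Suppose now that $\Phi_{\sigma\rho_p}(y)\to y$ for every $\sigma\in S_n$. The normalized characters of the $\pi_p$ converge to the regular character of $\Gamma$. So $\Phi_{\rho_p}$ converges to the projection onto the $\hat\Gamma$-invariant vectors. It follows that $y$ is invariant under both $\hat\Gamma$ and $S_n$. There is no quantum group strictly between $S_5$ and $S_5^+$ \cite[Theorem 7.10]{Ban18}, so $y$ is invariant under $S_5^+$. For $m\geq6$, the quantum group $S_m^+$ is topologically generated by $S_m$ and $S_{m-1}^+$ \cite[Theorem 3.3]{BCF20}. By induction $y$ is invariant under $S_n^+$, so it is a Temperley-Lieb element.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{The proof of Lemma \ref{lem:Separately}}\label{sec:Appendix}

We keep the notation of Section \ref{sec:Twist}. Suppose the lemma is false. Then for $p$ in an infinite set of primes there are test operators $D_p$ with
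\[
\dist(D_p,\cE)\to0,\qquad\|[Z_1,D_p]\|_2\to0,\qquad\|[Z_2,D_p]\|_2\to0 .
\]
Call a norm bounded sequence $a_p\in\End(\cK_p)$ \emph{central} if $\|[a_p,D_p]\|_2\to0$. The central sequences form a C$^*$-algebra. Let $\mathfrak L$ be the set of bounded sequences $x_p\in\End(H)\otimes M_{n_p}$ for which $\ad x_p$ is central. This is a complex Lie algebra containing $x_1$ and $x_2$. From now on we omit $p$ from the notation for sequences.

\subsection{Producing an action of $SL_3(\bbZ)^\ell$}

The operators $\ad(h_1\otimes e_{aa})$ commute, and their eigenvalues lie in the field generated by those of $h_1$. By the choice of the $\xi_a$, the operator $Z_1=\sum\xi_a\ad(h_1\otimes e_{aa})$ separates their joint eigenspaces. So each of them is a fixed polynomial in $Z_1$, and
\begin{equation}\label{eq:Diagonal}
h_1\otimes e_{aa}\in\mathfrak L\qquad(1\leq a\leq\ell).
\end{equation}
Put $h=h_1h_2h_1$, which is invertible. For $a<b$ we compute
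\[
[h_1\otimes e_{aa},[h_1\otimes e_{bb},x_2]]=-i\,h\otimes J_{ab}(u_{ab}),
\]
so $h\otimes J_{ab}(u_{ab})\in\mathfrak L$. For distinct $a,b,c$ we also have
\[
[J_{ab}(u),J_{bc}(u')]=J_{ac}(uu').
\]
The elements $J_{12}(1),J_{13}(1),J_{23}(1)$ span the perfect Lie algebra $\mathfrak{so}_3$, and $h\otimes\mathfrak{so}_3\subset\mathfrak L$. Taking brackets gives $h^k\otimes\mathfrak{so}_3\subset\mathfrak L$ for all $k\geq1$. Both $1$ and $h^{-1}$ are linear combinations of positive powers of $h$. So $\mathfrak L$ contains $1\otimes\mathfrak{so}_3$ and $h^{-1}\otimes\mathfrak{so}_3$. For $b=3+i$, it therefore contains
\begin{align*}
[h^{-1}\otimes J_{12}(1),\,h\otimes J_{2b}(1)]&=1\otimes J_{1b}(1),\\
[h^{-1}\otimes J_{13}(1),\,h\otimes J_{3b}(u_{3b})]&=1\otimes J_{1b}(\pi_p(s_i)).
\end{align*}

Let $\mathcal U$ be the group of sequences of unitaries in $M_{n_p}$ whose conjugation action on $\cK_p$ is central. If $1\otimes T\in\mathfrak L$ and $T$ is skew-adjoint, then $e^T\in\mathcal U$. The elements $J_{1b}(1)$ with $b\geq2$ generate $\mathfrak{so}_\ell$, so $SO(\ell)\subset\mathcal U$. For $u=\pi_p(s_i)$ and $b=3+i$, the group $\mathcal U$ also contains
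\[
\exp\big(\tfrac\pi2J_{1b}(u)\big)\exp\big(-\tfrac\pi2J_{1b}(1)\big).
\]
This is the diagonal matrix with $u$ in position $1$, $u^{-1}$ in position $b$, and $1$ elsewhere. Conjugating by signed permutation matrices in $SO(\ell)$, we can put $u$ and $u^{-1}$ in any two positions.

Let $\Gamma=SL_3(\bbZ)^\ell$ act on $\bbC^\ell\otimes L_p$ by block diagonal matrices, through $\pi_p$. Let $\Gamma_0$ be the subgroup of elements whose sequence of images lies in $\mathcal U$. For any $g,g'\in SL_3(\bbZ)$, we have just seen that $\Gamma_0$ contains elements of the forms $(g,*,1,1,\dots)$ and $(g',1,*,1,\dots)$. Their commutator is $([g,g'],1,\dots,1)$. Since $SL_3(\bbZ)$ is perfect, $\Gamma_0$ contains the first factor, and by symmetry $\Gamma_0=\Gamma$.

\subsection{The limit of the test operators}

The $\Gamma$-invariant vectors in $\cK_p$ form the space $H\bar H\otimes\operatorname{Diag}_\ell\otimes1$, where $\operatorname{Diag}_\ell\subset M_\ell$ denotes the diagonal matrices. By Lemma \ref{lem:Group}, the self-adjoint operator $D_p$ differs from its compression to this space by $o(1)$ in $\|\cdot\|_2$. Identify the subspaces $H\bar H\otimes M_\ell\otimes1\subset\cK_p$ with the fixed space $H\bar H\otimes M_\ell$. Along a subsequence, the compressions of $D_p$ converge to a nonzero positive operator $D$ on this space. It has the following properties.
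\begin{enumerate}[(1)]
\item The range of $D$ lies in $H\bar H\otimes\operatorname{Diag}_\ell$.
\item $D$ commutes with conjugation by $SO(\ell)$, and by \eqref{eq:Diagonal} with $\ad(h_1\otimes e_{11})$.
\item $D$ lies in $\cF\otimes B(M_\ell)$, and it vanishes on the range of the cup.
\end{enumerate}

A matrix all of whose $SO(\ell)$-conjugates are diagonal is a scalar. So by (1) and (2), the range of $D$ is $E\otimes1$ for a nonzero graded subspace $E\subset H\bar H$. The operator $\ad(h_1\otimes e_{11})$ preserves this range, and it sends $e\otimes1$ to $(\ad h_1)e\otimes e_{11}$. Hence $\ad h_1$ vanishes on $E$.

By Lemma \ref{lem:h}, the operator $\ad h_1$ is invertible on the entry $(H\bar H)_{\one v}$ for every $v\neq\one$. Therefore $E_{\one v}=0$ for all $v\neq\one$.

On the other hand, by (3) the projection onto $E$ lies in $\cF$. By Fact \ref{fact:Flat}, $E$ is then the middle space $H(\beta)$ of a nonzero subobject $\beta\subset\bar\alpha\otimes\alpha$. Since $\alpha$ is simple and $E$ is orthogonal to the range of the cup, $\beta$ does not contain the unit. So $\beta$ contains a simple object $v\neq\one$, and $E_{\one v}=\Hom(v,\beta)\neq0$. This contradiction proves Lemma \ref{lem:Separately}. \qed

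\begin{thebibliography}{IMPPS15}

\bibitem[AMP23]{AMP23} N.~Afzaly, K.~Morrison and D.~Penneys, \emph{The classification of subfactors with index at most $5\frac14$}, Mem. Amer. Math. Soc. 284 (2023). arXiv:1509.00038.

\bibitem[AH99]{AH99} M.~Asaeda and U.~Haagerup, \emph{Exotic subfactors of finite depth with Jones indices $(5+\sqrt{13})/2$ and $(5+\sqrt{17})/2$}, Comm. Math. Phys. 202 (1999).

\bibitem[Ban99]{Ban99} T.~Banica, \emph{Symmetries of a generic coaction}, Math. Ann. 314 (1999).

\bibitem[Ban18]{Ban18} T.~Banica, \emph{Homogeneous quantum groups and their easiness level}. arXiv:1806.06368.

\bibitem[BC25]{BC25} D.~Bisch and J.~C\'aceres, \emph{New hyperfinite subfactors with infinite depth}. arXiv:2509.00227.

\bibitem[BJ97]{BJ97} D.~Bisch and V.~F.~R.~Jones, \emph{Algebras associated to intermediate subfactors}, Invent. Math. 128 (1997).

\bibitem[BNP07]{BNP07} D.~Bisch, R.~Nicoara and S.~Popa, \emph{Continuous families of hyperfinite subfactors with the same standard invariant}, Internat. J. Math. 18 (2007). arXiv:math/0604460.

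\bibitem[BCF20]{BCF20} M.~Brannan, A.~Chirvasitu and A.~Freslon, \emph{Topological generation and matrix models for quantum reflection groups}, Adv. Math. 363 (2020). arXiv:1808.08611.

\bibitem[BCV25]{BCV25} M.~Brannan, E.~Culf and M.~Vernooij, \emph{Quantum expanders and property (T) discrete quantum groups}. arXiv:2502.01974.

\bibitem[BV15]{BV15} A.~Brothier and S.~Vaes, \emph{Families of hyperfinite subfactors with the same standard invariant and prescribed fundamental group}, J. Noncommut. Geom. 9 (2015). arXiv:1309.5354.

\bibitem[BDJ08]{BDJ08} N.~Brown, K.~Dykema and K.~Jung, \emph{Free entropy dimension in amalgamated free products}, Proc. London Math. Soc. 97 (2008). arXiv:math/0609080.

\bibitem[Bur15]{Bur15} R.~Burstein, \emph{Group-type subfactors and Hadamard matrices}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem[DGGJ22]{DGGJ22} P.~Das, M.~Ghosh, S.~Ghosh and C.~Jones, \emph{Unitary connections on Bratteli diagrams}. arXiv:2211.03822.

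\bibitem[EK98]{EK98} D.~Evans and Y.~Kawahigashi, \emph{Quantum symmetries on operator algebras}, Oxford University Press, 1998.

\bibitem[FRW11]{FRW11} M.~Foreman, D.~Rudolph and B.~Weiss, \emph{The conjugacy problem in ergodic theory}, Ann. of Math. 173 (2011).

\bibitem[GN08]{GN08} S.~Gelaki and D.~Nikshych, \emph{Nilpotent fusion categories}, Adv. Math. 217 (2008).

\bibitem[Hjo01]{Hjo01} G.~Hjorth, \emph{On invariants for measure preserving transformations}, Fund. Math. 169 (2001).

\bibitem[IMPPS15]{IMPPS15} M.~Izumi, K.~Morrison, D.~Penneys, E.~Peters and N.~Snyder, \emph{Subfactors of index exactly 5}, Bull. London Math. Soc. 47 (2015). arXiv:1406.2389.

\bibitem[Jon83]{Jon83} V.~F.~R.~Jones, \emph{A converse to Ocneanu's theorem}, J. Operator Theory 10 (1983).

\bibitem[Jon00]{Jon00} V.~F.~R.~Jones, \emph{The planar algebra of a bipartite graph}, in Knots in Hellas '98, World Scientific, 2000.

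\bibitem[JMS14]{JMS14} V.~F.~R.~Jones, K.~Morrison and N.~Snyder, \emph{The classification of subfactors of index at most 5}, Bull. Amer. Math. Soc. 51 (2014). arXiv:1304.6141.

\bibitem[Kit26]{Kit26} K.~Kitamura, \emph{Classifiable C*-algebras have quantum symmetries}. arXiv:2609.16999.

\bibitem[Kri76]{Kri76} W.~Krieger, \emph{On ergodic flows and the isomorphism of factors}, Math. Ann. 223 (1976).

\bibitem[LMP15]{LMP15} Z.~Liu, K.~Morrison and D.~Penneys, \emph{1-supertransitive subfactors with index at most $6\frac15$}, Comm. Math. Phys. 334 (2015).

\bibitem[Lub94]{Lub94} A.~Lubotzky, \emph{Discrete groups, expanding graphs and invariant measures}, Birkh\"auser, 1994.

\bibitem[MP14]{MP14} K.~Morrison and E.~Peters, \emph{The little desert? Some subfactors with index in the interval $(5,3+\sqrt5)$}, Internat. J. Math. 25 (2014). arXiv:1205.2742.

\bibitem[Nic26]{Nic26} R.~Nicoara, \emph{Intersections of standard invariants of commuting square subfactors}. arXiv:2612.06034.

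\bibitem[Pis15]{Pis15} G.~Pisier, \emph{Quantum expanders and growth of group representations}. arXiv:1503.07937.

\bibitem[Pop94]{Pop94} S.~Popa, \emph{Classification of amenable subfactors of type II}, Acta Math. 172 (1994).

\bibitem[Pop08]{Pop08} S.~Popa, \emph{On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. 21 (2008).

\end{thebibliography}

\end{document}
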